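\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\uu}{\bm u}
\newcommand{\sG}{\mathsf G}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{\|#1\|_*}

\title{Sharp Eigenstate Thermalisation for Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

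\begin{document}

\begin{abstract}
We determine the size and the distribution of the largest fluctuation in the Eigenstate Thermalisation Hypothesis for Wigner matrices. For any deterministic observable, the maximum over all pairs of eigenvectors behaves as for a Haar matrix, even in the tails. This replaces the factor $N^\epsilon$ in the bound of Cipolloni, Erd\H{o}s and Henheik by the optimal logarithmic one, and gives a Gumbel law for observables of large effective rank. Only $4+\epsilon$ moments of the entries are needed. The main ingredient is a comparison along Brownian motion on the orthogonal or unitary group.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Eigenstate Thermalisation Hypothesis (ETH)} of Deutsch \cite{Deutsch} and Srednicki \cite{Srednicki} predicts that every single eigenstate of a chaotic quantum system reproduces thermal averages. Its mathematical counterpart is \emph{Quantum Unique Ergodicity} \cite{RS}. For an $N\times N$ Wigner matrix $W$ with orthonormal eigenvectors $\uu_1,\dots,\uu_N$ and a deterministic observable $A$, the quantity to be controlled is
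\[
\mathcal M(A):=\max_{i,j}\big|\av{\uu_i,A\uu_j}-\delta_{ij}\av A\big|,\qquad \av A:=\frac1N\Tr A .
\]

The first bound with the correct power of $N$ was proved in \cite{CES1} in terms of the operator norm of $A$. After the works \cite{BL1,CES2} on projections and on the bulk, Cipolloni, Erd\H{o}s and Henheik \cite{CEH} showed that, with very high probability,
\begin{equation}\label{eq:old}
\mathcal M(A)\le N^{\epsilon}\,\frac{\av{|\mathring A|^2}^{1/2}}{\sqrt N},\qquad \mathring A:=A-\av A,
\end{equation}
for any $\epsilon>0$, provided that all moments of the entries are finite. Estimates of this type have since been extended to Wigner-type, deformed and correlated ensembles \cite{RE,CEH2,EHR}. To our knowledge, \eqref{eq:old} has remained the best bound for a general observable. The possibility of a logarithmic factor was raised, for coordinate projections, in \cite[Remark 1.5]{BL1}.

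Finer results are known in two directions. Individual overlaps are asymptotically Gaussian in various regimes \cite{BY,BL1,CES2,BC,BCLX,Quant}, but this does not control a maximum over $N^2$ pairs. Sharp results on maxima concern rank one observables, i.e.\ eigenvector entries. Benigni and Lopatto \cite{BL2} proved optimal delocalisation, and Gumbel laws were obtained by Bao, Bucht and Schnelli \cite{BBS} at the edge and by Osman \cite{Osman}. The latter work is the closest to ours. It treats the largest entry of the whole eigenvector matrix, for complex matrices and for real ones that match the GOE to four moments. For Haar matrices, see \cite{Jiang,EM}.

We show that \emph{any} maximum of polynomially many overlaps has asymptotically the same law as for a Haar matrix, with a relative error in the tail probabilities (Theorem~\ref{thm:Haar}). In particular (Theorem~\ref{thm:ETH}),
\[
\mathcal M(A)\lesssim \sqrt{\frac{\log N}{N}}\,\av{|\mathring A|^2}^{1/2}+\frac{\log N}{N}\,\|\mathring A\|,
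\]
and neither term can be improved. We assume $p>4$ moments and obtain the optimal polynomial failure probability for each $p$.

The proof does not use \eqref{eq:old}, Dyson Brownian motion or moment matching. Instead we conjugate $W$ by a Brownian motion on the orthogonal or unitary group. This flow does not move the eigenvalues, and it makes the eigenvectors Haar distributed in polylogarithmic time. We show that the law of $W$ is almost stationary for it: in a cumulant expansion of the generator the Gaussian part cancels exactly, the fourth cumulant is negligible, and the third one is small by a sign symmetry.

Infinitesimal rotations are a familiar device in Stein's method \cite{CM}. Cumulant expansions on the microscopic scale were recently used for eigenvalue statistics by Bourgade and Huang \cite{BH}. Comparisons that preserve small probabilities appear in \cite{EX,Osman}, and regularised eigenvectors in \cite{BL2}. Further borrowed ideas are credited where they are used.

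\subsection*{Notations}
We write $[N]=\{1,\dots,N\}$, $\av{\bm x,\bm y}=\sum_a\overline{x(a)}y(a)$ and $\|A\|_2=(\Tr A^*A)^{1/2}$, and $E^{ab}$ denotes a matrix unit. Constants $c,C$ may change from line to line, and $N$ is always sufficiently large. An event holds \emph{with very high probability} if it fails with probability at most $N^{-D}$ for every fixed $D$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le N^\xi Y$ with very high probability for every fixed $\xi>0$, uniformly in all deterministic parameters.

\section{Main results}

Let $W=W^*$ have eigenvalues $\lambda_1\le\dots\le\lambda_N$, and let $U=(\uu_1,\dots,\uu_N)$ be any measurable choice of corresponding orthonormal eigenvectors, real if $W$ is real.

\begin{assumption}\label{ass}
The entries $(w_{ab})_{a\ge b}$ are independent and centred, with $\E|w_{ab}|^2=1/N$ for $a>b$. Either $W$ is real ($\beta=1$), or $W$ is complex ($\beta=2$) and $\E w_{ab}^2=\sigma/N$ for $a>b$, with a fixed $\sigma\in\C$, $|\sigma|<1$. For some fixed $p>4$ we have $\max_{a,b}\E|\sqrt Nw_{ab}|^p\le C$.
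\end{assumption}

The matrices of \cite{CEH} satisfy this for every $p$, so for them $D$ below is arbitrary.

\begin{theorem}[Sharp Eigenstate Thermalisation]\label{thm:ETH}
Let $W$ satisfy Assumption~\ref{ass}.
\begin{itemize}
\item[(a)] For every $0<D<p/2-2$ there is $C_D$ such that, for any deterministic $A\in\C^{N\times N}$,
\begin{equation}\label{eq:ETH}
\P\bigg(\mathcal M(A)>C_D\Big[\sqrt{\tfrac{\log N}{N}}\,\av{|\mathring A|^2}^{1/2}+\tfrac{\log N}{N}\|\mathring A\|\Big]\bigg)\le N^{-D}.
\end{equation}
\item[(b)] Let $A=A_N$ be Hermitian, and real if $\beta=1$, with $\|\mathring A\|_2^2/(\|\mathring A\|^2\log^3N)\to\infty$. Then for $y\in\R$,
\[
\P\bigg(\frac{\beta N}{2}\frac{\mathcal M(A)^2}{\av{\mathring A^2}}-b_N\le y\bigg)\to\exp(-\ee^{-y}),\qquad
b_N:=2\log N-\begin{cases}\frac12\log(8\pi\log N),&\beta=1,\\ \log2,&\beta=2.\end{cases}
\]
\end{itemize}
\end{theorem}

\subsection{Comparison with the Haar measure}
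Let $\G=\mathrm O(N)$ for $\beta=1$ and $\G=\mathrm U(N)$ for $\beta=2$. Throughout, $O$ is Haar distributed on $\G$ and independent of $W$. We measure observables in the conjugation invariant norm
\[
\nn A:=|\av A|+N^{-1/2}\av{|\mathring A|^2}^{1/2},\qquad\text{so that}\quad \|A\|\le\|A\|_2\le N\nn A .
\]
For a finite set $\mathcal T$ of triples $(i,j,A)\in[N]^2\times\C^{N\times N}$ and $Q=(\bm q_1,\dots,\bm q_N)\in\G$, put
\[
Z(Q):=\max_{(i,j,A)\in\mathcal T}|\av{\bm q_i,A\bm q_j}|.
\]

\begin{theorem}[Haar universality of maximal overlaps]\label{thm:Haar}
Let $W$ satisfy Assumption~\ref{ass}, and fix $L>0$ and $0<D<p/2-2$. There is $c=c(p,D)>0$ such that
\begin{equation}\label{eq:Haar}
(1-N^{-c})\,\P\big(Z(O)>x+N^{-c}\big)-N^{-D}\le\P\big(Z(U)>x\big)\le(1+N^{-c})\,\P\big(Z(O)>x-N^{-c}\big)+N^{-D},
\end{equation}
uniformly in $x\in\R$ and in deterministic sets $\mathcal T$ of at most $N^L$ triples with $\nn A\le1$.
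\end{theorem}

\begin{remark}[Optimality]
Part (b) shows that the first term in \eqref{eq:ETH} is needed. So is the second, since $\mathcal M(E^{11})$ is of order $\log N/N$ by \eqref{eq:Haar}.

The range of $D$ is optimal up to its endpoint. Take i.i.d.\ entries with $\P(|\sqrt Nw_{ab}|>t)\sim t^{-q}$, where $q>p$. With probability at least $cN^{2-q/2}$, one entry $w_{ab}$ with $a,b\le N/2$ exceeds $100$ in modulus while the rest of $W$ has norm at most $3$. Then an eigenvector concentrates on $\{a,b\}$, and $\mathcal M(A)\ge1/2$ for $A=I_{N/2}\oplus(-I_{N/2})$. For $q<4$ the extreme eigenvectors localise with probability tending to one \cite{BGP}. We do not treat the borderline case $p=4$, and we do not optimise $c$.
\end{remark}

\begin{remark}[Further consequences]\
\begin{itemize}
\item[(i)] Take the triples $(i,i,\frac N2E^{aa})$. Then Jiang's Gumbel law \cite{Jiang} for $\max_{i,a}|u_i(a)|$ holds for all Wigner matrices, without the moment matching that \cite[Theorem 1.3]{Osman} requires for $\beta=1$. Likewise, $\|\uu_i\|_\infty$ obeys the Gumbel law of a uniform unit vector for every deterministic index $i$.
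\item[(ii)] For Hermitian traceless $A$ with $\nn A=1$, the triple $(i,i,\frac12+N^{-c/2}A)$ detects the sign of $\av{\uu_i,A\uu_i}$. Hence the Haar central limit theorem for this overlap transfers to every index $i$.
\end{itemize}
\end{remark}

\subsection{Proof of Theorem~\ref{thm:ETH}}
The columns $\bm o_i$ of $O$ satisfy, for $1\le t\le\sqrt N$,
\begin{equation}\label{eq:HW}
\P\Big(|\av{\bm o_i,\mathring A\bm o_j}|>\frac CN\big(\sqrt t\,\|\mathring A\|_2+t\|\mathring A\|\big)\Big)\le C\ee^{-t}.
\end{equation}
For $i=j$ this is the Hanson--Wright inequality for a normalised Gaussian vector. For $i\ne j$, conditioning on $\bm o_j$ bounds the overlap by $C\sqrt{t/N}\|\mathring A\bm o_j\|$, and $\sqrt N\|\mathring A\bm o_j\|\le C(\|\mathring A\|_2+\sqrt t\|\mathring A\|)$, again by Hanson--Wright.

We may assume that $A=\mathring A$ and $\|A\|_2=N$. Apply Theorem~\ref{thm:Haar} to $\mathcal T=[N]^2\times\{A\}$, with a slightly larger $D$. Part (a) follows from \eqref{eq:HW} with $t=(D+3)\log N$.

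For (b) it suffices to treat $O$, and we may take $A=N\operatorname{diag}(a_m)$. Here $\sum a_m=0$, $\sum a_m^2=1$, and $\alpha:=\max|a_m|=o(\log^{-3/2}N)$. Fix $n$. The first $n$ columns of $O$ can be realised as $Y(Y^*Y)^{-1/2}$ with a standard Gaussian $N\times n$ matrix $Y$. So the $n\times n$ corner of $O^*AO$ equals $X+O_\prec(N^{-1/2})$, where
\[
X=\sum_ma_m(\bm\gamma_m\bm\gamma_m^*-I)
\]
with independent standard Gaussian vectors $\bm\gamma_m$. This has the covariance of a GOE/GUE matrix $\Xi$ with off-diagonal variance $1$ and diagonal variance $2/\beta$.

We use Zaitsev's theorem \cite[Theorem 1.1]{Zaitsev}. Let $X$ be a sum of independent centred vectors $\zeta$ in a fixed dimension, each satisfying $|\E\av{\zeta,v}^2\av{\zeta,w}^{k-2}|\le\frac12k!(\alpha'\|w\|)^{k-2}\E\av{\zeta,v}^2$ for all $k\ge3$ and all $v,w$. Let $\Xi$ be centred Gaussian with the covariance of $X$. Then $\P(X\in B)\le\P(\operatorname{dist}(\Xi,B)\le h)+C\ee^{-ch/\alpha'}$ for Borel sets $B$ and $h>0$, and the same holds with $X$ and $\Xi$ exchanged.

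In our case $\alpha'=C_n\alpha$. Choose $h=\alpha^{1/2}\log^{1/4}N$, so that $h\sqrt{\log N}\to0$ and $h/(\alpha\log N)\to\infty$, and put $x_N^2=2(b_N+y)/\beta$. Then the probability that $k$ given entries on or above the diagonal of $O^*AO$ all exceed $x_N$ in modulus is $1+o(1)$ times the product of the corresponding Gaussian tails. By exchangeability of the columns this is uniform in the positions. The Gaussian tails sum to $\ee^{-y}+o(1)$ above the diagonal and to $o(1)$ on it. Hence the factorial moments of the number of exceedances converge to those of a Poisson variable with mean $\ee^{-y}$, which proves (b). \qed

\section{Comparison with the Haar measure: Proof of Theorem~\ref{thm:Haar}}

The proof has three steps.
\begin{itemize}
\item[\bf 1.] \textbf{A priori estimates.} Derive crude bounds on eigenvectors and eigenvalue gaps (Proposition~\ref{prop:apriori}).
\item[\bf 2.] \textbf{Rotation flow.} Compare $W$ with $OWO^*$ for smooth statistics (Proposition~\ref{prop:flow}).
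\item[\bf 3.] \textbf{Removing the regularisation.} Pass from smooth statistics to $Z$ (Proposition~\ref{prop:remove}).
\end{itemize}

We first truncate the entries, in the spirit of \cite{LY}. Choose $\tau\in(0,1/10]$ with $p(1/2-\tau)-2>D$, and let $T=N^{1/2-\tau}$. For $\chi=\sqrt Nw_{ab}$, let $\mathcal B$ be the union of $\{|\chi|>T\}$ and an independent event of probability $T^{-p}$. Then $\P(\mathcal B)\le CT^{-p}$ and $\E[|\chi|^2\mid\mathcal B]\le CT^2$. On $\mathcal B$, replace $\chi$ by an independent variable that is bounded by $CT$ and has the mean and the real covariance matrix of $\chi$ given $\mathcal B$; four atoms suffice. All first and second moments are preserved, and $W$ changes with probability at most $CN^2T^{-p}=o(N^{-D})$. So from now on we replace the bound on the $p$-th moment by
\begin{equation}\label{eq:bdd}
|w_{ab}|\le CN^{-\tau},\qquad \E|w_{ab}|^4\le CN^{-2}.
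\end{equation}

\begin{proposition}[Step 1: A priori estimates]\label{prop:apriori}
Under \eqref{eq:bdd} the following hold.
\begin{itemize}
\item[(a)] $\max_{k,a}|u_k(a)|\prec N^{-1/2}$, and $\#\{k:\lambda_k\in I\}\prec1+N|I|$ simultaneously for all intervals $I$.
\item[(b)] For deterministic $|d_a|\le1$ we have $\max_{k,l,m}|\sum_ad_au_k(a)u_l(a)u_m(a)|\prec N^{-1/2-\tau/2}$, also if some of the three factors are conjugated.
\item[(c)] If $\beta=2$, then $\max_{k,l}|\av{\overline{\uu_k},B\uu_l}|\prec N^{-1/2}\|B\|$ for deterministic $B$.
\item[(d)] For fixed $K\ge1$ and $\xi>0$, $\P(\lambda_{i+K}-\lambda_i\le\vartheta/N)\le N^\xi\vartheta^K$ uniformly in $i$ and $\vartheta\in[N^{-1/4},1]$.
\end{itemize}
\end{proposition}

The proof is given in Appendix~\ref{app}. We now define the smooth statistics. Let $\epsilon>0$ be small and $\eta:=N^{-1-\epsilon}$. Fix a smooth nondecreasing $\theta$ with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. For $E\in\R$ and Hermitian $H$, set
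\[
\varphi_E(x):=\theta\Big(2-\frac{|x-E|}\eta\Big),\qquad n_E(H):=\Tr\theta\Big(1-\frac{H-E}\eta\Big).
\]
Since $\|W\|\le N$, every eigenvalue is within $\eta$ of the grid $\mathcal E:=\eta\mathbb Z\cap[-N,N]$. Let $\bm g=(\bm g_1,\bm g_2,\dots)$ be independent standard Gaussian vectors, real or complex according to $\beta$, and independent of $(U,W,O)$. A \emph{block} is one of the functions $n_E(H)$, or the real or imaginary part of
\begin{equation}\label{eq:block}
\av{\varphi_E(H)\bm g_m,\,A\,\varphi_{E'}(H)\bm g_{m'}}
\end{equation}
with a deterministic observable $A$. A \emph{test} is a smooth $[0,1]$-valued function of a bounded number of blocks whose $r$-th derivatives are bounded by $C_rN^{r\epsilon}$.

\begin{proposition}[Step 2: Rotation flow]\label{prop:flow}
There is $\epsilon=\epsilon(\tau)>0$ with the following property. Let $1\le\Lambda\le N$, and suppose that, uniformly in deterministic $A$,
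\begin{equation}\label{eq:hyp}
\max_{k,l}|\av{\uu_k,A\uu_l}|\prec N^\epsilon\Lambda\nn A .
\end{equation}
Let $(s_\alpha)$ be polynomially many tests whose observables satisfy $\nn A\le1/\Lambda$. Then for any $D>0$,
\begin{equation}\label{eq:flow}
\P\big(\max_\alpha s_\alpha(W)=1\big)\le(1+N^{-\epsilon})\,\P\big(\max_\alpha s_\alpha(OWO^*)>0\big)+N^{-D},
\end{equation}
and the same holds with $W$ and $OWO^*$ exchanged.
\end{proposition}

\begin{proposition}[Step 3: Removing the regularisation]\label{prop:remove}
Under \eqref{eq:bdd}, the bound \eqref{eq:hyp} holds with $\Lambda=1$, and \eqref{eq:Haar} holds for every $D>0$ with some $c=c(\tau,D)>0$.
\end{proposition}

These are proved in Sections~\ref{sec:flow} and~\ref{sec:remove}. Theorem~\ref{thm:Haar} follows from Proposition~\ref{prop:remove}, used with $D+1$, and the truncation. \qed

\section{Rotation flow: Proof of Proposition~\ref{prop:flow}}\label{sec:flow}

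Constants $C$ in factors $N^{C\epsilon}$ are absolute, and $\epsilon$ is small compared with $\tau$. For $\beta=1$ we split each observable into its entrywise real and imaginary parts, so that all matrices and vectors are real. For $\beta=2$, note that the complex conjugate of \eqref{eq:block} has the same form with $A^*$. We therefore add the adjoints to the list of observables.

\subsection{Preliminaries}
Call $(H,\bm g)$ \emph{regular} if the eigenvalues and an eigenbasis of $H$ satisfy
\[
|u_k(a)|\le N^{-1/2+C\epsilon},\qquad\#\{k:\lambda_k\in I\}\le N^{C\epsilon}(1+N|I|),\qquad|\av{\uu_k,\bm g_m}|+|\av{\uu_k,A\uu_l}|\le N^{C\epsilon}
\]
for all indices and intervals, and for all $\bm g_m$ and $A$ in use. By Proposition~\ref{prop:apriori}(a) and \eqref{eq:hyp}, $(W,\bm g)$ is regular with very high probability. Regularity implies
\begin{equation}\label{eq:sum}
\sup_{E}\sum_k\frac1{|\lambda_k-E|+\eta}\le N^{1+C\epsilon},\qquad\|A\uu_k\|\le N^{1/2+C\epsilon}.
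\end{equation}

\begin{lemma}[Stability]\label{lem:stab}
If $(H,\bm g)$ is regular and $H'$ differs from $H$ by $O(N^{-\tau})$ in one symmetric pair of entries, then $(H',\bm g)$ is regular, with a larger $C$.
\end{lemma}

\begin{proof}
The counting bound follows by interlacing. Let $\sum_kc_k\uu_k$ be a unit eigenvector of $H'$ with eigenvalue $\lambda'$. The eigenvalue equation gives $|\lambda'-\lambda_k||c_k|\le N^{-1-\tau+C\epsilon}\|c\|_1$. Use this if $|\lambda'-\lambda_k|>1/N$, and use $|c_k|\le1$ otherwise. By \eqref{eq:sum}, $\|c\|_1\le N^{C\epsilon}+N^{-\tau+C\epsilon}\|c\|_1$. Hence $\|c\|_1\le2N^{C\epsilon}$, and the remaining bounds follow by linearity.
\end{proof}

Write $\dd^r$ for the $r$-th derivative in $H$, and put $[V]_{kl}:=N\av{\uu_k,V\uu_l}$. A \emph{combination of weight $w$} is a linear combination whose coefficients do not depend on the directions $V_s$ and have absolute sum at most $w$. For regular $H$ we have $|[E^{ab}]_{kl}|\le N^{C\epsilon}$.

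\begin{lemma}[Derivatives]\label{lem:der}
Let $(H,\bm g)$ be regular and $0\le r\le5$. Then $\dd^r\varphi_E(H)[V_1,\dots,V_r]$ is a combination of weight $N^{C\epsilon}$ of the matrices $\uu_k\uu_l^*\prod_{s=1}^r[V_s]_{k_sl_s}$. For $r\ge1$, the $r$-th derivative of any block is a combination of weight $N^{C\epsilon}$ of the products $\prod_{s=1}^r[V_s]_{k_sl_s}$.
\end{lemma}

\begin{proof}
In terms of divided differences, the Daleckii--Krein formula reads
\[
\dd^r\varphi_E(H)[V_1,\dots,V_r]=\sum_{\pi\in S_r}\sum_{k_0,\dots,k_r}\varphi_E[\lambda_{k_0},\dots,\lambda_{k_r}]\,\uu_{k_0}\uu_{k_r}^*\prod_{s=1}^r\av{\uu_{k_{s-1}},V_{\pi(s)}\uu_{k_s}}.
\]
Take an almost analytic extension $\tilde\varphi$ of $\varphi_E$, supported in $|z-E|\le3\eta$, with $|\bar\partial\tilde\varphi|\le C|\Im z|^{r+1}\eta^{-r-2}$. On this support, $|x-z|^{-1}\le C\eta|\Im z|^{-1}(|x-E|+\eta)^{-1}$ for real $x$. The Helffer--Sj\"ostrand formula therefore gives
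\[
|\varphi_E[x_0,\dots,x_r]|\le C\eta\prod_{s=0}^r(|x_s-E|+\eta)^{-1}.
\]
By \eqref{eq:sum}, the divided differences have absolute sum at most $N^{r+C\epsilon}$. This proves the first claim, and the second for \eqref{eq:block}. Finally, $\dd n_E(H)[V]=\eta^{-1}\Tr\psi(H)V$, where $\psi$ is a bump function on the scale $\eta$, to which the same argument applies.
\end{proof}

Without regularity, the same formulas give bounds that are polynomial in $N$ and $\max_m\|\bm g_m\|$. Events of very small probability can therefore be discarded in all expectations below.

For $\beta=2$, let $\sigma_{ab}:=N\E w_{ab}^2$ for $a\ne b$, and $\sigma_{aa}:=\Re\sigma$. This is a step function of $a-b$, so Fourier expansion on $\mathbb Z/2N\mathbb Z$ gives
\begin{equation}\label{eq:Fourier}
\sigma_{ab}=\sum_{s}\mu_s(J_s)_{aa}\overline{(J_s)_{bb}},\qquad J_s:=\operatorname{diag}(\ee^{\ii\pi sa/N})_{a\in[N]},\qquad\sum_s|\mu_s|\le C\log N .
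\end{equation}

\subsection{Reduction to an estimate on the generator}
Define
\[
\Phi:=N^{-D-1}+\frac S{1+S},\qquad S:=\sum_\alpha\exp\big[(s_\alpha-\tfrac12)\log^2N\big].
\]
Then
\begin{equation}\label{eq:sandwich}
\mathbf 1(\max s_\alpha=1)\le\Phi\le\mathbf 1(\max s_\alpha>0)+2N^{-D-1}.
\end{equation}
Regard $\Phi$ as a function of the vector $(y_\iota)$ of all blocks. Each $s_\alpha$ depends on boundedly many of them, and $F(S)=S/(1+S)$ satisfies $|S^rF^{(r)}(S)|\le C_rF(S)$. Therefore
\begin{equation}\label{eq:tame}
\sum_{\iota_1,\dots,\iota_r}|\partial_{\iota_1}\cdots\partial_{\iota_r}\Phi|\le N^{2r\epsilon}\Phi,\qquad r\le6 .
\end{equation}
Let $f(Q):=\E\,\Phi(QWQ^*,\bm g)$, and let $\Delta$ be the Laplacian on $\mathrm{SO}(N)$ or $\mathrm{SU}(N)$ for the Hilbert--Schmidt metric.

\begin{lemma}[Approximate stationarity]\label{lem:gen}
For every $Q$ we have $|\Delta f(Q)|\le N^{1-2\epsilon}f(Q)$.
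\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Let $P_t=\ee^{t\Delta/N}$. By Lemma~\ref{lem:gen}, $|\partial_tP_tf|\le N^{-2\epsilon}P_tf$. Thus $f(I)=(1+O(N^{-2\epsilon}t))P_tf(I)$ for $t=\log^2N$.

The Ricci curvature of the group is $\beta(N+2)/4-1\ge N/5$, see \cite[Appendix F]{AGZ}. So the Bakry--\'Emery estimate gives $\|\nabla P_tf\|_\infty\le\ee^{-t/5}\|\nabla f\|_\infty$. Since $\|\nabla f\|_\infty$ and the diameter are polynomial in $N$, the value $P_tf(I)$ equals the Haar average of $f$ up to an error smaller than any power of $N$. This average is $\E\,\Phi(OWO^*,\bm g)$, because $W$ commutes with elements of $\G$ of any determinant. Now \eqref{eq:sandwich} gives both claims.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gen}}
The law of $\bm g$ is rotation invariant, so conjugating $H$ by $Q$ has the same effect on $\E_{\bm g}\Phi$ as replacing each $A$ by $Q^*AQ$. This preserves $\nn A$. Hence we may assume $Q=I$. For the same reason, for $X$ in the Lie algebra of $\G$,
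\[
\frac{\dd}{\dd s}\Big|_{s=0}\E_{\bm g}\Phi(\ee^{sX}H\ee^{-sX},\bm g)=\E_{\bm g}R_X(H),\qquad R_X:=-\sum_\iota\partial_\iota\Phi\cdot y_\iota^X .
\]
Here $y^X_\iota$ is the block $y_\iota$ with $A$ replaced by $[X,A]$, and $y^X_\iota=0$ for the blocks $n_E$. Let $X$ run through an orthonormal basis of the Lie algebra, and set
\[
\Omega_n(H)[V_1,\dots,V_n]:=\frac1N\sum_X\dd^nR_X(H)\big[[X,V_1],V_2,\dots,V_n\big].
\]
Then $\dd\Omega_n=\Omega_{n+1}$. Since the centre of $\mathrm U(N)$ acts trivially, for both values of $\beta$ we have
\begin{equation}\label{eq:Lap}
N^{-1}\Delta f(I)=\E\,\Omega_1(W)[W].
\end{equation}

\subsubsection{Structure of $\Omega_n$}
Let $(H,\bm g)$ be regular and $n\le5$. By the chain rule, \eqref{eq:tame} and Lemma~\ref{lem:der}, $\dd^nR_X[V_1,\dots,V_n]$ is a combination of weight $N^{C\epsilon}\Phi$ of the products
\[
\av{\uu_{k_0},[X,A]\uu_{l_0}}\prod_{s=1}^n[V_s]_{k_sl_s},
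\]
with coefficients independent of $X$. We sum over $X$ using the completeness relations
\[
\sum_X\av{\bm x,X\bm y}\av{\bm x',X\bm y'}=\begin{cases}\frac12\av{\bm x,\bm x'}\av{\bm y,\bm y'}-\frac12\av{\bm x,\bm y'}\av{\bm x',\bm y},&\beta=1,\\-\av{\bm x,\bm y'}\av{\bm x',\bm y},&\beta=2.\end{cases}
\]
After expanding $[X,A]$ and $[X,V_1]$, the pair $(\bm x,\bm y)$ is $(\uu_{k_0},A\uu_{l_0})$ or $(A^*\uu_{k_0},\uu_{l_0})$. The pair $(\bm x',\bm y')$ is $(\uu_{k_1},V_1\uu_{l_1})$ or $(V_1^*\uu_{k_1},\uu_{l_1})$. In each resulting product, the inner product without $V_1$ is a Kronecker delta or an overlap of $A$, so it is at most $N^{C\epsilon}$. Hence $\Omega_n$ is a combination of weight $N^{C\epsilon}\Phi$ of the monomials
\begin{equation}\label{eq:mono}
\av{\bm p,V_1\bm q}\prod_{s=2}^n[V_s]_{k_sl_s},
\end{equation}
where \emph{one of $\bm p,\bm q$ is an eigenvector and the other has the form $\uu_k$ or $A\uu_k$}. In particular, $\|\bm p\|\|\bm q\|\le N^{1/2+C\epsilon}$.

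\subsubsection{Cumulant expansion}
We expand the explicit factor $W$ in \eqref{eq:Lap} entry by entry, up to the fourth cumulant; see \cite{HK} for the real and complex formulas. The remainder for the entry $(a,b)$ is at most $C\E|w_{ab}|^5\le CN^{-2-\tau}$ times the expected supremum of $|\Omega_5|$. Here the directions are supported on this entry, and the supremum is over all values $O(N^{-\tau})$ of the entry.

If $(W,\bm g)$ is regular, then so are these modified matrices, by Lemma~\ref{lem:stab}. Their blocks differ from those of $W$ by at most $N^{-\tau+C\epsilon}$, so $\Phi$ changes by at most a factor $2$, by \eqref{eq:tame}. Each monomial \eqref{eq:mono} is at most $N^{C\epsilon}$ in these directions. The total remainder is therefore at most $N^{-\tau+C\epsilon}f(I)$.

The second order term is $\E\,\Omega_2(W)[W',W']$, with an independent copy $W'$ of $W$. If $W'$ is replaced by a GOE/GUE matrix $\Xi$, this term vanishes. Indeed, $\E_\Xi\,\dd^2R_X[\Xi_s,\Xi_s]$ with $\Xi_s=\ee^{sX}\Xi\ee^{-sX}$ does not depend on $s$, and its derivative at zero is $2\E_\Xi\,\dd^2R_X[[X,\Xi],\Xi]$. So at second order only the diagonal entries and, for $\beta=2$, the covariances $\sigma_{ab}/N$ contribute.

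All remaining terms are expectations of combinations of weight $N^{C\epsilon}\Phi$ of the sums
\[
\Sigma_n=\sum_{a,b}\kappa_{ab}\av{\bm p,E^{ab}\bm q}\prod_{s=2}^n[V_s]_{k_sl_s},\qquad n=2,3,4 .
\]
Each $V_s$ is $E^{ab}$ or $E^{ba}$, and the $\kappa_{ab}=O(N^{-n/2})$ are deterministic. We claim that all these sums are at most $N^{-\tau/2+C\epsilon}$, simultaneously with very high probability. Since $f\ge N^{-D-1}$, this proves the lemma for small $\epsilon$.

\emph{Diagonal terms and $n=4$.} The terms with $a=b$ contribute at most $N^{-n/2+C\epsilon}\|\bm p\|\|\bm q\|\le N^{-1/2+C\epsilon}$. Similarly, $|\Sigma_4|\le N^{-2+C\epsilon}\|\bm p\|_1\|\bm q\|_1\le N^{-1/2+C\epsilon}$.

\emph{The case $n=3$.} By symmetry, assume that $\bm q$ is an eigenvector. Then the index $b$ carries exactly three eigenvector entries. For each $a$, we sum over $b$ by Proposition~\ref{prop:apriori}(b), with weights proportional to $N^{3/2}\kappa_{ab}$. The two eigenvector entries at $a$ are bounded by regularity. This gives
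\[
|\Sigma_3|\le N^{-3/2}\cdot N^2\cdot N^{-1+C\epsilon}\|\bm p\|_1\cdot N^{-1/2-\tau/2}\le N^{-\tau/2+C\epsilon}.
\]

\emph{The case $n=2$, $\beta=2$.} Up to diagonal terms, \eqref{eq:Fourier} gives
\[
\Sigma_2=\sum_{a,b}\sigma_{ab}\overline{p(a)u_k(a)}\,q(b)u_l(b)=\sum_s\mu_s\overline{\av{\overline{\uu_k},J_s^*\bm p}}\,\av{\overline{\uu_l},J_s^*\bm q}.
\]
One of the two factors is $O_\prec(N^{-1/2})$, by Proposition~\ref{prop:apriori}(c). It remains to bound $\av{\overline{\uu_k},J_s^*A\uu_l}$.

Split $A=A_1+A_2$ according to whether the singular values are below or above $N^{3/4}$. By Proposition~\ref{prop:apriori}(c), $A_1$ contributes $O_\prec(N^{1/4})$. The trace norm of $A_2$ is at most $\|A\|_2^2N^{-3/4}\le N^{5/4}/\Lambda$. Applying \eqref{eq:hyp} to $\bm x\bm x^*$ gives $|\av{\bm x,\uu_k}|^2\prec N^{\epsilon-1}\Lambda$ for deterministic unit vectors $\bm x$. Hence $A_2$ contributes $O_\prec(N^{1/4+\epsilon})$, and $|\Sigma_2|\le N^{-1/4+C\epsilon}$. This proves the claim and Lemma~\ref{lem:gen}. \qed

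\section{Removing the regularisation: Proof of Proposition~\ref{prop:remove}}\label{sec:remove}

We fix $\epsilon$ as in Proposition~\ref{prop:flow}. The matrix $OWO^*$ has the eigenbasis $\widetilde U:=OU$, which is Haar distributed and independent of $W$.

\subsection{Proof of \eqref{eq:hyp} with $\Lambda=1$}
The bound \eqref{eq:hyp} is trivial for $\Lambda=N$. Suppose that it holds for some $\Lambda$, and let $\nn A=1/\Lambda$. Let $y$ run through the expressions \eqref{eq:block} with $E,E'\in\mathcal E$, $m\le N$ and $m'=m+N$.

For $OWO^*$ we have $\max|y|\prec1$, by \eqref{eq:HW} and Proposition~\ref{prop:apriori}(a). Applying \eqref{eq:flow} to the tests $\theta(|y|-N^\xi)$, we get $\max|y|\prec1$ for $W$ as well. Conditionally on $W$, each of the $N$ independent pairs $(\bm g_m,\bm g_{m+N})$ gives $|y|\ge c\|\varphi_E(W)A\varphi_{E'}(W)\|$ with probability at least $1/2$. Hence $\max_{k,l}|\av{\uu_k,A\uu_l}|\prec1$.

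This is \eqref{eq:hyp} with $\max(1,N^{-\epsilon}\Lambda)$ in place of $\Lambda$. After $\lceil1/\epsilon\rceil$ steps we reach $\Lambda=1$.

\subsection{Clusters of eigenvalues}
Split $[N]$ into \emph{clusters}, the maximal runs of indices whose consecutive eigenvalue gaps are at most $5\eta$. An index is \emph{isolated} if its cluster is a singleton. Put
\[
K:=\lceil(D+3)/\epsilon\rceil,\qquad\nu:=N^{-\epsilon/(16K)},\qquad M:=N^{4K+1}.
\]
Let $\mathcal G$ be the event on which the following hold.
\begin{itemize}
\item[(i)] Every cluster has at most $K$ elements.
\item[(ii)] All entries of $\widetilde U^*A\widetilde U$ are at most $\nu^{-1/4}$ in modulus, for all $A$ occurring in $\mathcal T$.
\item[(iii)] For $H=W$ and $H=OWO^*$, and for each $i$, there are $E\in\mathcal E$ with $|E-\lambda_i|\le\eta$ and $m\le M$ such that $\varphi_E(H)\bm g_m$ is within $KN^{-2}$ of the $i$-th eigenvector.
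\end{itemize}
Then $\P(\mathcal G^c)\le N^{-D-1}$. For (i) and (ii) this follows from Proposition~\ref{prop:apriori}(d) and \eqref{eq:HW}. Given (i), the support of $\varphi_E$ contains at most $K$ eigenvalues, so each $m$ succeeds in (iii) independently with probability at least $c_KN^{-4K}$.

Let $Z^-$ be defined like $Z$, but using only triples in which both $i$ and $j$ are isolated; an empty maximum is zero. Let $Z^+(Q):=\max_RZ(QR)$, where $R$ runs over the subgroup of $\G$ that is block diagonal with respect to the clusters. Thus $Z^-\le Z\le Z^+$. The next lemma shows that clusters are harmless in the rotated model.

\begin{lemma}\label{lem:cluster}
For $t\ge0$,
\begin{align}
\P\big(Z^-(\widetilde U)>t\big)&\ge(1-N^{-\epsilon/2})\,\P(Z(O)>t),\label{eq:minus}\\
\P\big(\{Z^+(\widetilde U)>t+\sqrt\nu\}\cap\mathcal G\big)&\le(1+N^{-\epsilon/8})\,\P(Z(O)>t).\label{eq:plus}
\end{align}
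\end{lemma}

\begin{proof}
Let $Q$ be any Haar matrix independent of $W$. If $Z(Q)>t\ge Z^-(Q)$, then the first triple attaining $Z(Q)$ contains an index that is not isolated. This triple is independent of $W$. By Proposition~\ref{prop:apriori}(d), a given index fails to be isolated with probability at most $\frac12N^{-\epsilon/2}$. Hence
\begin{equation}\label{eq:bad}
\P\big(Z(Q)>t\ge Z^-(Q)\big)\le N^{-\epsilon/2}\,\P(Z(O)>t).
\end{equation}
Taking $Q=\widetilde U$ gives \eqref{eq:minus}.

Next take $Q=\widetilde UR$, where $R$ is Haar distributed on the block diagonal subgroup, conditionally on everything else. Then $Q=O(UR)$ is Haar and independent of $W$, and $Z^-(Q)=Z^-(\widetilde U)$. Consider the event $\mathcal G\cap\{Z^+(\widetilde U)>t+\sqrt\nu,\ Z(\widetilde U)\le t\}$, and let $R_0$ and $(i,j,A)$ attain $Z^+(\widetilde U)$.

The columns $i,j$ of $R$ are uniformly distributed on a compact homogeneous space of dimension at most $4K$. So they are within $\nu$ of those of $R_0$ with conditional probability at least $c_K\nu^{4K}=c_KN^{-\epsilon/4}$. In that case (i) and (ii) give $Z(Q)\ge Z^+(\widetilde U)-C_K\nu^{3/4}>t\ge Z^-(Q)$. By \eqref{eq:bad}, the event considered has probability at most $C_KN^{-\epsilon/4}\P(Z(O)>t)$. This proves \eqref{eq:plus}.
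\end{proof}

\subsection{Proof of \eqref{eq:Haar}}
The function $n_E$ lies between $\#\{k:\lambda_k\le E\}$ and $\#\{k:\lambda_k<E+\eta\}$. Consequently
\[
\ell_{i,E}:=\theta(n_{E+\eta}-i+1)\,\theta(i-n_{E-2\eta})
\]
equals one if $|\lambda_i-E|\le\eta$, and it vanishes unless $|\lambda_i-E|<2\eta$. Similarly,
\[
\ell^-_{i,E}:=\ell_{i,E}\,\theta(2-n_{E+2\eta}+n_{E-3\eta})
\]
equals one if $i$ is isolated and $|\lambda_i-E|\le\eta$. It vanishes unless $\lambda_i$ is the only eigenvalue in $(E-2\eta,E+2\eta)$.

Let $\alpha$ consist of a triple $(i,j,A)\in\mathcal T$, energies $E,E'\in\mathcal E$ and indices $m,m'\le M$, with $(E,m)=(E',m')$ if $i=j$. Write $\bm v=\varphi_E(H)\bm g_m$, $\bm v'=\varphi_{E'}(H)\bm g_{m'}$ and $\chi(\zeta)=\theta(2-|\zeta|/\nu)$. For a level $t\ge\nu$, define
\[
s_\alpha:=\ell_{i,E}\,\ell_{j,E'}\,\chi(\|\bm v\|^2-1)\,\chi(\|\bm v'\|^2-1)\,\chi(\av{\bm v,\bm v'}-\delta_{ij})\,\theta\Big(\frac{|\av{\bm v,A\bm v'}|-t}\nu\Big).
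\]
Define $s^-_\alpha$ in the same way with $\ell^-$ in place of $\ell$. These are tests with observables $A$ and $I$, so Proposition~\ref{prop:flow} applies with $\Lambda=1$. On $\mathcal G$ we have the implications
\begin{align}
Z(U)>t+2\nu\ &\Longrightarrow\ \max s_\alpha(W)=1,&
\max s_\alpha(OWO^*)>0\ &\Longrightarrow\ Z^+(\widetilde U)>t-C_K\nu^{3/4},\label{eq:imp1}\\
Z^-(\widetilde U)>t+2\nu\ &\Longrightarrow\ \max s^-_\alpha(OWO^*)=1,&
\max s^-_\alpha(W)>0\ &\Longrightarrow\ Z(U)>t/(1+2\nu).\label{eq:imp2}
\end{align}
The two implications on the left follow from (iii) and $\|A\|\le N$.

If $s_\alpha>0$, then $\bm v$ and $\bm v'$ lie in the spectral subspaces of the clusters of $i$ and $j$. Normalising them, and orthogonalising them if $i\ne j$, changes them by $O(\nu)$ and turns them into the columns $i,j$ of some $\widetilde UR$. Together with (i) and (ii), this proves the right half of \eqref{eq:imp1}. If $s^-_\alpha>0$, then $\bm v$ and $\bm v'$ are multiples of $\uu_i$ and $\uu_j$ with squared norms at most $1+2\nu$. This proves the right half of \eqref{eq:imp2}.

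Set $c:=\epsilon/(40K)$, so that $3\sqrt\nu\le N^{-c}$. The upper bound in \eqref{eq:Haar} is trivial for $x<N^{-c}$. Otherwise take $t=x-2\nu$, and combine \eqref{eq:imp1}, \eqref{eq:flow} with $D+1$, and \eqref{eq:plus} at the level $x-2\sqrt\nu$.

The lower bound is trivial for $x<0$, and by \eqref{eq:HW} also for $x>\nu^{-1/4}$. Otherwise take $t=(1+2\nu)x+\nu$, so that $t+2\nu\le x+N^{-c}$. Then combine \eqref{eq:minus}, \eqref{eq:imp2} and the exchanged form of \eqref{eq:flow}. \qed

\appendix

\section{A priori estimates: Proof of Proposition~\ref{prop:apriori}}\label{app}

All bounds below are uniform over the ensembles that satisfy our assumptions with given constants.

\subsection{Weak local law and proof of (a)}
Let $G(z)=(W-z)^{-1}$, and let $m=m(z)$ be the Stieltjes transform of the semicircle law. Thus $m+1/m=-z$ and $|m|\le1$. For $\xi>0$ and $\kappa:=\min(\tau,\xi/2)/3$ we claim that, with very high probability,
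\begin{equation}\label{eq:LL}
\max_{a,b}|G_{ab}(z)-m\delta_{ab}|\le CN^{-\kappa}\quad\text{for all }|\Re z|\le N^2,\ N^{-1+\xi}\le\Im z\le2 .
\end{equation}
Part (a) follows at once, by bounding the spectral measures by $\Im G_{aa}$. For real matrices, a law of this form is \cite[Theorem 2.2]{HKM}. We recall the standard argument in order to cover the complex case.

Let $G^{(a)}$ be the resolvent of the minor without row and column $a$. Let $\Gamma_a$ be the largest modulus of its entries, and let $\bm h$ be the removed column without $w_{aa}$. The large deviation bounds of \cite[Section 3]{HKM}, which allow complex variables, together with decoupling and the Ward identity give
\[
\max_b|(G^{(a)}\bm h)_b|+\big|\av{\bm h,G^{(a)}\bm h}-N^{-1}\Tr G^{(a)}\big|\prec N^{-\tau}\Gamma_a+\Big(\frac{\Gamma_a}{N\Im z}\Big)^{1/2}\prec N^{-3\kappa}(1+\Gamma_a).
\]
By a grid argument this holds for all $z$ simultaneously. For $b,b'\ne a$ we have
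\[
G_{ba}=-(G^{(a)}\bm h)_bG_{aa},\qquad G_{bb'}=G^{(a)}_{bb'}-(G^{(a)}\bm h)_bG_{ab'},\qquad 1/G_{aa}=w_{aa}-z-\av{\bm h,G^{(a)}\bm h}.
\]
Suppose that $\max|G_{ab}|\le2$. Then $\Gamma_a\le3$, $G_{ba}=O_\prec(N^{-3\kappa})$ and $1/G_{aa}=-z-\av G+O_\prec(N^{-3\kappa})$. Averaging over $a$ gives $|\av G-m||\av G-1/m|\le N^{-2\kappa}$.

At $\Im z=2$ the supposition holds and $|\av G-1/m|\ge2$. Now decrease $\Im z$. The distance $|m-1/m|=|z^2-4|^{1/2}$ decreases, so continuity gives $|\av G-m|\le3N^{-\kappa}$ as long as the supposition holds. This yields \eqref{eq:LL}, hence $\max|G_{ab}|\le3/2$, so the supposition never fails. \qed

\subsection{Sign symmetry and proof of (b)}
We use Lemmas~\ref{lem:stab} and~\ref{lem:der} without observables and with an arbitrarily small $\epsilon$. To lighten the notation we write $\prec$ for bounds up to factors $N^{C\epsilon}$. For $E_1,E_2,E_3\in\mathcal E$, let
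\[
t_a:=\prod_{s=1}^3(\varphi_{E_s}(W)\bm g_s)(a),\qquad T:=\sum_ad_at_a,
\]
with conjugations as required. Then $\E_{\bm g}|T|^2$ dominates the squared modulus of each sum in (b) whose three eigenvalues are within $\eta$ of $E_1,E_2,E_3$. Put $\gamma=\tau/2$ and $\Gamma=N^{-1/2-\gamma}$. By Jensen's and Markov's inequalities, it suffices to show that $\E|T|^{2n}\le C_n\Gamma^{2n}$ for each $n$.

Define
\begin{equation}\label{eq:Psi}
\Psi(T):=(\Gamma^2+|T|^2)^n,\qquad\Theta(T):=\overline T(\Gamma^2+|T|^2)^{n-1}.
\end{equation}
Then $|\nabla^r\Theta|\le C\Psi\Gamma^{-1-r}$ and $\Psi\le2T\Theta+(2\Gamma^2)^n$. Let $\mathfrak m$ be the maximum of $\E\Psi(T)$ over all ensembles obtained from $W$ by deterministic sign changes of entries. These ensembles all satisfy our assumptions, and we let $W$ denote any one of them.

The quantity $t_a$ and its first three derivatives in any one entry are $O_\prec(N^{-3/2})$, so those of $T$ are $O_\prec(N^{-1/2})$. This remains true if the entry is changed by $O(N^{-\tau})$. Such a change moves $T$ by less than $\Gamma$, and so changes $\Psi$ by a bounded factor. Hence the third derivatives of $t_a\Theta(T)$ are $O_\prec(N^{-3/2+3\gamma}\Psi/\Gamma)$.

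Let $J=I-2E^{aa}$. We pass from $W$ to $JWJ$ by changing the signs of $N-1$ entries, one at a time. The first two moments are unchanged, and the third absolute moments are $O(N^{-3/2})$. By Taylor expansion, $\E t_a\Theta(T)$ changes in total by $O_\prec(N^{-2+3\gamma}\mathfrak m/\Gamma)$.

On the other hand, $J\bm g$ has the law of $\bm g$, and $(W,\bm g)\mapsto(JWJ,J\bm g)$ sends $t_a$ to $-t_a$ and $T$ to $T-2d_at_a$. Therefore
\[
2|\E t_a\Theta(T)|\prec N^{-2+3\gamma}\mathfrak m/\Gamma+N^{-3}\mathfrak m/\Gamma^2 .
\]
Summing over $a$ gives $\E T\Theta(T)\prec N^{-1/2+4\gamma}\mathfrak m$. Since $4\gamma\le1/5$, we get $\mathfrak m\le o(1)\mathfrak m+(2\Gamma^2)^n$, as required. \qed

\subsection{Transposed overlaps and proof of (c)}
For real $\sigma$ and entries with all moments, (c) is contained in \cite{CES1}, whose self-improving scheme we adapt. It is used above only when $\sigma\ne0$.

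Fix a small $\xi>0$, and in this subsection let $\eta:=N^{-1+\xi}$. Consider spectral parameters $z,z'$ with imaginary parts $\pm\eta$ and real parts in $[-2N,2N]$. Write $G=G(z)$, $\sG=G(z')^{\mathrm t}$ and $m'=m(z')$. By (a), $|G|_{aa}\prec1$ and $|\sG|_{aa}\prec1$. Suppose that for some $\Lambda\ge N^\xi$, uniformly in $z,z'$ and $\|B\|\le1$,
\begin{equation}\label{eq:Lam}
\big\||G|^{1/2}B|\sG|^{1/2}\big\|_2\prec\sqrt N\Lambda .
\end{equation}
This holds for $\Lambda=N$. With $\gamma:=\kappa/4$, we will prove that for $\|B'\|\le1$,
\begin{equation}\label{eq:R}
R(B'):=\av{GB\sG B'}\prec\Lambda^2N^{-\gamma/2}.
\end{equation}
Since
\[
|G(E\pm\ii\eta)|\le C\int_{-2N}^{2N}\frac{\Im G(x+\ii\eta)}{|x-E|+\eta}\,\dd x,
\]
the bound \eqref{eq:R} with $B'=B^*$ improves $\Lambda$ in \eqref{eq:Lam} to $\Lambda N^{-\gamma/4}$. After finitely many steps, \eqref{eq:Lam} holds with $\Lambda=N^\xi$. The spectral theorem then gives $|\av{\uu_k,B\overline{\uu_l}}|\prec\eta\sqrt N\Lambda=N^{-1/2+2\xi}$, which proves (c).

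\emph{Consequences of \eqref{eq:Lam}.} Consider a product of resolvents, transposed or not, separated by bounded deterministic matrices. Call a link between neighbouring resolvents \emph{mixed} if exactly one of them is transposed. After splitting each resolvent into two square roots, a mixed link costs $\sqrt N\Lambda$ in Hilbert--Schmidt norm, and any other link costs $1/\eta$ in operator norm. In a trace the number of mixed links is even. In particular, $R(B')\prec\Lambda^2$.

Put $M:=GB\sG B'$ and $\omega_a:=\||\sG|^{1/2}B'\bm e_a\|$, so that $\sum_a\omega_a^2\prec N$. Let $\partial_{ab}$ be the derivative in the direction $E^{ab}$, and let $\partial$ stand for $\partial_{ab}$ or $\partial_{ba}$. Then for $r\le2$,
\begin{equation}\label{eq:dM}
\partial^rM_{ba}\prec\sqrt N\Lambda\omega_a,\qquad\partial^rR\prec\Lambda^2 .
\end{equation}
Changing $w_{ab}$ by $O(N^{-\tau})$ adds $\sum_{x,y\in\{a,b\}}c_{xy}GE^{xy}G$ to $G$, with $c_{xy}=O(N^{-\tau})$ by \eqref{eq:LL}. So \eqref{eq:dM} persists under such changes, and $R$ moves by $O_\prec(N^{-\tau}\Lambda^2)$.

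\emph{Diagonal $B'$.} Let $\widetilde B$ be diagonal with $\widetilde B_{bb}=N^{-1}\sum_a\sigma_{ab}B'_{aa}$, so that $\|\widetilde B\|\le|\sigma|\|B'\|$. Since $G=m-m(W+m)G$,
\[
T:=R(B')-mm'R(\widetilde B)=O_\prec(1)-m\av{WM}-m^2R(B')-mm'R(\widetilde B).
\]
Define $\Psi$ and $\Theta$ by \eqref{eq:Psi}, now with $\Gamma=\Lambda^2N^{-\gamma}$. We expand $\E\av{WM}\Theta$ to the second cumulant. By \eqref{eq:dM}, the remainder and the corrections from the diagonal variances are
\[
O_\prec\Big(N^{-5/2}\sum_{a,b}\sqrt N\Lambda\omega_aN^{2\gamma}\Psi/\Gamma\Big)=O_\prec(N^{3\gamma}\Psi/\Lambda).
\]
The second order term is $N^{-2}\sum_{a,b}\E(\partial_{ba}+\sigma_{ab}\partial_{ab})(M_{ba}\Theta)$.

If the derivative acts on $\Theta$, then by \eqref{eq:Fourier} we obtain $N^{-3}\nabla\Theta$ times traces of five resolvents. These have at least three, hence exactly four, mixed links. They contribute $O_\prec(\Lambda^4\Psi/(N\eta\Gamma^2))=O_\prec(N^{2\gamma-\xi}\Psi)$. Otherwise we use
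\[
\partial_{ba}M_{ba}=-G_{bb}M_{aa}-(GB\sG)_{ba}(\sG B')_{ba},\qquad\partial_{ab}M_{ba}=-G_{ba}M_{ba}-(GB\sG)_{bb}(\sG B')_{aa}.
\]
The two products of $(b,a)$-entries give traces of three resolvents with two mixed links, which contribute $O_\prec(\Lambda^2/(N\eta))$. The other two products give $-\av GR(B')-Y$, where
\[
Y:=\sum_s\mu_sR(J_s^*)\av{\sG B'J_s}.
\]
By \eqref{eq:LL}, $\av GR(B')+Y=mR(B')+m'R(\widetilde B)+O_\prec(N^{-\kappa}\Lambda^2)$. This cancels the last two terms of $T$.

Altogether $\E T\Theta=o(1)\E\Psi$. Hence $\E\Psi\le C_n\Gamma^{2n}$ for every $n$, that is, $T\prec\Gamma$. Iterating $R(B')=mm'R(\widetilde B)+O_\prec(\Gamma)$ for $\lceil\log^2N\rceil$ steps and using $|\sigma|<1$, we obtain $R(B')\prec\Lambda^2N^{-\gamma}$ for diagonal $B'$.

\emph{General $B'$.} Repeat the argument with $\widetilde B=0$ and $\Gamma=\Lambda^2N^{-\gamma/2}$. Now $Y\prec\Lambda^2N^{-\gamma}$ by the diagonal case, so $Y$ is an error term. This proves \eqref{eq:R}. \qed

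\subsection{Small gaps and proof of (d)}
We follow the reduction to a small ball estimate used in \cite{NTV}. Let $\mu_k,\bm v_k$ be the eigenvalues and eigenvectors of the minor without row and column $a$, and let $\bm h$ be the removed column without $w_{aa}$. The eigenvalue equation for $\uu_i$ gives
\[
|\av{\bm v_k,\bm h}||u_i(a)|\le|\lambda_i-\mu_k|.
\]
If $\lambda_{i+K}-\lambda_i\le\vartheta/N$, then by interlacing the right-hand side is at most $\vartheta/N$ for $i\le k<i+K$. By (a), with very high probability at least $N^{1-\xi/2}$ indices $a$ satisfy $|u_i(a)|^2\ge1/(2N)$. By Markov's inequality it therefore suffices to prove that, for each $a$,
\[
\P(\mathcal Q\le2K\vartheta^2)\le C_K\vartheta^K,\qquad\mathcal Q:=\sum_{k=i}^{i+K-1}|\av{\bm v_k,\sqrt N\bm h}|^2 .
\]
Condition on the minor. It is independent of $\bm h$, and its eigenvectors are delocalised by (a). Let $\bm\gamma$ be a standard Gaussian vector in $\R^{\beta K}$, viewed as having $K$ real or complex components, and put $\bm t=\vartheta^{-1}\sum_k\gamma_k\bm v_k$. Then
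\[
\P(\mathcal Q\le2K\vartheta^2)\le\ee^K\E\,\ee^{-\mathcal Q/2\vartheta^2}=\ee^K\E_{\bm\gamma}\prod_b\E\exp\big(\ii\Re(\overline{t_b}\sqrt Nh_b)\big).
\]
If $\|\bm\gamma\|\le N^{1/8}$, then $\max_b|t_b|=o(1)$. The third moments of $\sqrt Nh_b$ are bounded, and $|\sigma|<1$ in the complex case. So each factor has modulus at most $\ee^{-c|t_b|^2}$. The right-hand side is thus at most $\ee^K\E\,\ee^{-c\|\bm\gamma\|^2/\vartheta^2}+\ee^K\P(\|\bm\gamma\|>N^{1/8})\le C_K\vartheta^K$. \qed

\end{document}
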